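\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,xspace,framed}
\usepackage[margin=24mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Enc}{Enc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{\bf The Factor-2 Barrier for Vertex Cover:\\ Almost-Linear-Size Hardness and the CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
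A $2$-approximate minimum vertex cover can be found in $O(\log n)$ rounds in the \CONGEST model, and in bipartite graphs, even a $(1+\eps)$-approximation takes only polylogarithmic time. We study the cost of going below the factor $2$ in general graphs. Our main theorem is a hardness reduction of almost linear size. For all $\eps,\delta>0$, we give a randomized reduction from 3SAT formulas with $N$ clauses to graphs with $n\le N^{1+\delta}$ nodes and maximum degree at most $n^\delta$. Satisfiable formulas yield an independent set of size $(1/2-\eps)n$, and unsatisfiable formulas yield none of size larger than $\eps n$. The recent proof that every factor below $2$ is NP-hard needs $N^{\poly(1/\eps)}$ nodes.

It follows that if 3SAT requires circuits of size $2^{N^{1-o(1)}}$, then for every constant $\eps>0$, a $(2-\eps)$-approximation requires $n^{1-o(1)}$ rounds in the \CONGEST model. This holds for randomized algorithms with unlimited local computation, and on graphs where $n^{1+\delta}$ rounds suffice to find an optimal solution. It also follows that vertex cover has no analogue of the subexponential-time algorithm for unique games, unless 3SAT can be solved in randomized time $2^{N^{1-\Omega(1)}}$.
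\end{abstract}

\section{Introduction \& Related Work}

A vertex cover of an $n$-node graph $G=(V,E)$ is a set of nodes that touches every edge, or equivalently, the complement of an independent set. The minimum vertex cover (MVC) problem asks for a smallest such set. In its distributed version, $G$ is also the communication network, and each node has to decide whether it joins the cover. The matched nodes of a maximal matching form a $2$-approximation, and such a matching can be found in $O(\log n)$ randomized rounds with short messages~\cite{II86}. This paper is about the cost of any constant improvement over the factor $2$.

\medskip
\noindent\textbf{MVC in the LOCAL model.}
If messages may be arbitrarily long, the factor $2$ is no obstacle. A $(1+\eps)$-approximation can be computed in $\poly(\log n/\eps)$ rounds, even deterministically~\cite{GKM17,RG20}, and $\Omega(\log n)$ rounds are needed for a sufficiently small constant $\eps$~\cite{GS14}. The algorithms collect low-diameter clusters at single nodes and solve them by brute force.

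\medskip
\noindent\textbf{MVC in the CONGEST model.}
With messages of $O(\log n)$ bits, brute force is still allowed, but collecting a cluster is expensive. An optimal cover requires $\tilde\Omega(n^2)$ rounds~\cite{CKP17}. Faour and Kuhn~\cite{FK20} gave a polylogarithmic-time approximation scheme for bipartite graphs, and they asked whether a factor below $2$ can be achieved efficiently in general graphs. Faour, Fuchs, and Kuhn~\cite{FFK21} extended the scheme to weighted graphs, obtained factors below $2$ for graphs of bounded arboricity, and raised the question again. Such factors are also within reach if the optimum is small~\cite{BKS19}. The usual route to \CONGEST lower bounds goes through two-party communication complexity, and its limitations for approximation problems are discussed in~\cite{BCD19}.

\medskip
\noindent\textbf{Hardness of approximating MVC.}
NP-hardness was shown for all factors below $7/6$~\cite{Has01}, then $1.36$~\cite{DS05}, and then $\sqrt2$~\cite{KMS23}. Khot and Regev~\cite{KR08} derived hardness for all factors below $2$ from the unique games conjecture, and a recent preprint by OpenAI~\cite{OAI26} proves this directly from label cover.

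For distributed algorithms, the \emph{size} of a reduction is decisive. A node of small degree receives only about $T$ words in $T$ rounds, so its unlimited computation can be replaced by a table with about $2^T$ entries. A strong round lower bound therefore needs hardness against nearly exponential running times. The reduction of~\cite{OAI26} turns an instance of size $N$ into a graph with $N^{\poly(1/\eps)}$ nodes. It is thus compatible with a $(2-\eps)$-approximation in time $2^{n^{0.01}}$, or in $n^{0.01}$ rounds, for some $\eps>0$. This was a real possibility, because unique games do have a subexponential-time algorithm~\cite{ABS15}, and because factors slightly below $2$ are known to allow savings over exhaustive search~\cite{BCL19,MT18}. To our knowledge, reductions of almost linear size were known only up to the factor $7/6$, by combining~\cite{Has01} with~\cite{MR10}.

\subsection{Contributions}

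Our main result is that hardness up to the factor $2$ holds with almost no blow-up in size. Throughout, $\eps$ and $\delta$ are constants and $N$ is sufficiently large.

\begin{theorem}\label{thm:reduction}
For all $\eps,\delta\in(0,1/4)$, there is a randomized polynomial-time algorithm that maps a 3-CNF formula $\varphi$ with $N$ clauses to a graph $G$ with $n=n(N)\le N^{1+\delta}$ nodes. With probability $1-o(1)$, the graph has maximum degree at most $n^\delta$ and diameter $O(1/\delta)$, and the following holds.
\begin{itemize}
\item If $\varphi$ is satisfiable, $G$ has an independent set of size at least $(1/2-\eps)n$.
\item If $\varphi$ is unsatisfiable, every independent set of $G$ has size at most $\eps n$.
\end{itemize}
\end{theorem}

Let $s^*\in[0,1]$ be the infimum of all $s$ for which satisfiability of 3-CNF formulas with $N$ clauses can be decided by Boolean circuits of size $2^{O(N^s)}$. The assumption $s^*=1$ is weaker than the non-uniform exponential time hypothesis~\cite{IPZ01}. For example, it is consistent with an algorithm for 3SAT that runs in time $2^{N/\poly\log N}$.

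\begin{theorem}\label{thm:congest}
Let $\eps,\delta\in(0,1]$ and $a\ge0$. Suppose that a randomized \CONGEST algorithm computes, with positive constant probability, a $(2-\eps)$-approximate vertex cover in $O(n^a)$ rounds on all graphs of maximum degree at most $n^\delta$ and diameter at most $\log n$. Then $a\ge s^*$.
\end{theorem}

If $s^*=1$, this answers the question of~\cite{FK20,FFK21}: the round complexity jumps from $O(\log n)$ at the factor $2$ to $n^{1-o(1)}$ at every constant factor below $2$. The exponent is the best possible for graphs of small degree, since a graph of maximum degree $n^\delta$ can be collected at one node in $O(n^{1+\delta})$ rounds. Theorem~\ref{thm:reduction} needs no assumption, but the round lower bound does depend on $s^*$. We do not prove an unconditional round lower bound.

The reduction also shows that the algorithm of~\cite{ABS15} has no counterpart for vertex cover, unless 3SAT has one too.

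\begin{theorem}\label{thm:sequential}
If for some $\eps>0$ and $a\ge0$, a randomized sequential algorithm computes a $(2-\eps)$-approximate vertex cover in time $2^{O(n^a)}$, then for every $a'>a$, 3SAT can be solved with bounded error in time $2^{O(N^{a'})}$.
\end{theorem}

\subsection{Our Techniques in a Nutshell}

We take the following framework from~\cite{OAI26}. A node of the graph consists of a constant number $d$ of \emph{queries} to a constraint satisfaction problem (CSP), together with a weight for each possible answer to each query. Two nodes are adjacent if their weight vectors nearly cancel in a norm that is defined by the consistent answers. A large independent set gives an odd Lipschitz function, and the large entries of its gradient suggest answers.

In~\cite{OAI26}, a node is built from $\binom d2$ independent constraints, and the analysis freezes all but one of them. With only $N^{1+\delta}$ nodes, this cannot work. The constraints of a node must then come from one small region of the CSP, and each such region may well be satisfiable. We therefore have to show that the suggested answers cannot depend on the region. We do this in three steps.

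First, we smooth the Lipschitz function with Gaussian noise. Replacing one query by \emph{any} other query then changes the gradient by only $O(1)$ in Euclidean norm. Hence, if a variable occurs in many queries, a value that is suggested by all of them survives every change of a single query.

Second, we let the queries be independent sparse samples from a \emph{pool} of constantly many constraints, in the spirit of birthday repetition~\cite{AIM14}. The queries overlap, but a single query does not show where. The Loomis--Whitney inequality now implies that surviving values come from a short list that depends only on the pool. As the queries reveal little of the pool, the list essentially depends only on the variable and on the region, which we call the \emph{center}.

Third, we use random subcubes as centers. A constant number of samples does not determine a subcube, and hypercontractivity removes the dependence on the center. These steps are carried out in Section~\ref{sec:graph} and at the end of Section~\ref{sec:csp}.

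It remains to build a CSP of arbitrarily small value whose constraints fit into small subcubes. Embedding a CSP by routing goes back to~\cite{PS94,DM11}, and the loss in the gap can be controlled by fault-tolerant routing~\cite{BMV25}. In Section~\ref{sec:csp}, we instead route along \emph{random} walks of constant length. Every constant fraction of the edges contains a constant fraction of all walks, and this gives small value directly. We then reduce the alphabet by a composition in the style of~\cite{DH13}, with a repetition argument in the style of Feige and Kilian~\cite{FK00}.

\section{Model and Definitions}

\noindent\textbf{Communication Model:}
In the \CONGEST model, nodes have distinct $O(\log n)$-bit identifiers and proceed in synchronous rounds. In one round, $O(\log n)$ bits can cross each edge in each direction. We allow the nodes to know $n$ and the identifiers of their neighbors, to use private and shared randomness, and to evaluate arbitrary functions locally.

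\smallskip
\noindent\textbf{Constraint Satisfaction:}
A CSP consists of variables over a finite alphabet $\Sigma$ and a distribution over constraints. Its \emph{value} is the maximum, over all assignments, of the probability that a random constraint is satisfied. A partial assignment is \emph{consistent} if it satisfies every constraint all of whose variables it assigns.

In a \emph{centered CSP}, each constraint $e$ has four variables $v_1(e),\dots,v_4(e)$, not necessarily distinct. A constraint is sampled by first drawing a \emph{center} $c$ and then drawing $e$ from a distribution $\mu_c$. A \emph{pool} of size $P$ is obtained by drawing one center $c$ and then $P$ independent constraints $e_1,\dots,e_P$ from $\mu_c$. For a function $f$ of pools, let $\bar f(c)$ be its mean under $\mu_c^P$. The CSP is \emph{$(P,\eta)$-hiding} if for every $[0,1]$-valued $f$, every $i\in[4]$, and every possible value $v$ of $v_i(e)$,
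\begin{equation}\label{eq:hiding}
\E\big[\bar f(c)^2\mid v_i(e)=v\big]\ \le\ \E\big[\bar f(c)\mid v_i(e)=v\big]^{1+\eta}.
\end{equation}
Here, $c$ is a random center and $e\sim\mu_c$.

\smallskip
\noindent\textbf{Known Results:}
We use explicit asymptotically good binary linear codes, explicit constant-degree expanders, and the Hermite and Efron--Stein decompositions~\cite{OD14}. We also use the following four results.
\begin{description}
\item[Quasi-linear PCP \cite{BS08,Din07}.] There are a constant $\eps_0>0$ and a polynomial-time reduction from 3-CNF formulas with $N$ clauses to CSPs over a constant alphabet with between $N$ and $N\poly\log N$ equally weighted binary constraints. Each variable occurs in $O(1)$ constraints. The value is $1$ if the formula is satisfiable, and at most $1-\eps_0$ otherwise.

\item[Assignment testers \cite{BGH06,DR06,Din07}.] There are constants $k_0$ and $\rho_0>0$ and a polynomial-time algorithm that maps a Boolean circuit to a list of constraints, each on $k_0$ Boolean variables. The variables are the inputs of the circuit and auxiliary variables. Each accepted input extends to an assignment that satisfies all constraints. If an input has relative Hamming distance $D$ from the set of accepted inputs (with $D=1$ if this set is empty), then every extension violates at least a $\rho_0D$ fraction of the constraints.

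\item[Hypercontractivity {\cite[Chapter 10]{OD14}}.] For all $\mu_0,\lambda\in(0,1/2)$, there is $\eta>0$ such that the following holds in every dimension. Let $(y_i,y_i')$ be i.i.d.\ pairs of bits, where both bits have the same mean in $[\mu_0,1/2]$ and their correlation is in $[0,1-\lambda]$. Then $\E[g(y)g(y')]\le\E[g(y)]^{1+\eta}$ for every $[0,1]$-valued $g$.

\item[Loomis--Whitney inequality \cite{Fin92}.] Let $A$ be an event in a product of $d$ finite probability spaces. Let $A^{j}$ consist of the points that agree with some point of $A$ outside coordinate $j$. Then $\Pr[A]^{d-1}\le\prod_{j=1}^d\Pr[A^j]$.
\end{description}
All distributions that our reduction uses can be sampled in polynomial time up to an exponentially small error, which we ignore.

\section{From Centered CSPs to Vertex Cover}\label{sec:graph}

In this section, we construct the graph from the CSP that is provided by the following lemma. We prove the lemma in Section~\ref{sec:csp}. It is essential that $\eta$ does not depend on $\sigma$.

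\begin{lemma}\label{lem:csp}
For every integer $P\ge1$ and every $\delta\in(0,1)$, there is $\eta>0$ such that for every $\sigma\in(0,1)$, there are an alphabet $\Sigma$ and a randomized polynomial-time algorithm that maps a 3-CNF formula $\varphi$ with $N$ clauses to a centered CSP $\Psi$ over $\Sigma$. With probability $1-o(1)$, the following holds.
\begin{enumerate}
\item[(i)] The value of $\Psi$ is $1$ if $\varphi$ is satisfiable, and less than $\sigma$ otherwise.
\item[(ii)] $\Psi$ is $(P,\eta)$-hiding.
\item[(iii)] Some set of $N^{1+\delta}$ pools of size $P$ has probability $1-o(1)$, and each variable occurs in a random constraint with probability at most $4/N$.
\end{enumerate}
\end{lemma}

Given $\eps$ and $\delta$, we fix constants in the following order. Let
\[
\nu=\frac{\eps^3}{1536},\qquad \tau=\frac\nu2,\qquad C=\frac2{\sqrt\nu},\qquad h=\Big\lceil\Big(\frac{C+2}{\tau}\Big)^2\Big\rceil,\qquad \kappa=\Big(\frac\tau2\Big)^{4h}.
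\]
Let $d$ be a sufficiently large integer and $t=\eps\sqrt d/8$. In particular, we require $t\ge2$, $d\ge8h/\tau$, and $36h^3C^2/(d-3h)\le\kappa/4$. Next, choose $p\in(0,1/2)$ and then $P$ such that, with $p_0=p^{4h}(1-p)^{4d-4h}$,
\begin{equation}\label{eq:params}
4h(8dp)^{1/(d-1)}+4dp\le\frac\kappa4,\qquad \frac1{\sqrt{Pp_0}}\le\frac\kappa4,\qquad d(1-p)^{4P}\le\frac\eps8 .
\end{equation}
Let $\eta$ be given by Lemma~\ref{lem:csp} for $P$ and $\delta/3$. Finally, set $\beta=(4dp)^{1/\eta}$ and $\sigma=\frac\kappa4\big(\frac\beta{4h}\big)^4$, and let $\Psi$ be the resulting CSP. We assume that (i)--(iii) hold.

\subsection{The Graph}

We call the elements of $[P]\times[4]$ \emph{slots}, and we call $\{r\}\times[4]$ \emph{row} $r$. A pool places the variable $v_i(e_r)$ in slot $(r,i)$. A \emph{query} assigns variables to some of the slots and leaves the other slots blank. A \emph{mask} is a set of slots, and restricting a pool to a mask gives a query. Let $\Lambda=\Sigma^{[P]\times[4]}$. A partial assignment $\alpha$ \emph{covers} a query $q$ if $q$ is not entirely blank and $\alpha$ assigns all variables of $q$. In this case, $\alpha(q)\in\Lambda$ lists the values of these variables, with a fixed symbol in the blank slots.

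Consider real vectors $z$ with coordinates $(j,q,\lambda)$, where $j\in[d]$ is a \emph{position}, $q$ is a query that is not entirely blank, and $\lambda\in\Lambda$. We define the seminorm
\[
\norm z=\max_{\alpha\text{ consistent}}\ \sum_{j=1}^d\ \sum_{q:\ \alpha\text{ covers }q}|z_{j,q,\alpha(q)}| .
\]
It is monotone in the absolute values of the coordinates. For a tuple of queries $\bq=(q_1,\dots,q_d)$ and weights $s\in\R^{[d]\times\Lambda}$, let $z(\bq,s)$ have the entry $s_{j,\lambda}$ in each existing coordinate $(j,q_j,\lambda)$, and zeros elsewhere. Then
\begin{equation}\label{eq:norm}
\norm{z(\bq,s)}=\max_{\alpha\text{ consistent}}\ \sum_{j:\ \alpha\text{ covers }q_j}|s_{j,\alpha(q_j)}|\ \le\ \sum_{j=1}^d\norm{s_j}_\infty .
\end{equation}
Let $\psi$ be the map that truncates each coordinate of a vector to $[-1,1]$.

\begin{framed}
\noindent\textbf{Construction of \boldmath$G$}
\begin{enumerate}
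\item Sample $n_0=\lceil N^{1+2\delta/3}\rceil$ nodes independently as follows. Draw a pool and $d$ independent masks, each of which contains each slot independently with probability $p$. This gives a tuple $\bq$. Draw a standard Gaussian vector $g\in\R^{[d]\times\Lambda}$, and obtain $s$ by rounding each entry of $\psi(g)$ towards zero to a multiple of $1/d$. The \emph{vector} of the node is $z(\bq,s)$.
\item Call a node \emph{short} if its vector has norm at most $2t$, and \emph{long} otherwise. Join two long nodes with vectors $z,z'$ if $\norm{z+z'}\le2t$. Partition the short nodes into cliques of size $\lceil4/\eps\rceil$, the last of which may be smaller.
\item Add a tree of depth $O(1/\delta)$ and degree $O(N^{\delta/3})$ that has $o(n_0)$ new inner nodes and whose leaves are the sampled nodes.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:basic}
The graph $G$ can be built in polynomial time. With probability $1-o(1)$, it has the size, degree, and diameter claimed in Theorem~\ref{thm:reduction}. If $\Psi$ has value $1$, then with probability $1-o(1)$, it has an independent set of size $(1/2-\eps)n$.
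\end{lemma}
\begin{proof}
To evaluate $\norm{z+z'}$, it suffices to try all partial assignments to the at most $8P$ variables of the two nodes. The size and the diameter are immediate. If two long nodes share no variable, their vectors have disjoint supports, so that $\norm{z+z'}\ge\norm z>2t$. Adjacent long nodes therefore share a variable. By (iii) and a Chernoff bound, each of the polynomially many variables occurs in $O(n_0/N)=O(N^{2\delta/3})$ nodes. This bounds the degree.

Let $\alpha$ satisfy all constraints, and consider the linear function $\ell(z)=\sum_{j,q}z_{j,q,\alpha(q)}\le\norm z$. The nodes with $\ell(z)>2t$ are long and pairwise non-adjacent. By~\eqref{eq:params}, the probability that a node has an entirely blank query is at most $\eps/8$. Otherwise, $\ell(z)$ is a sum of $d$ i.i.d.\ symmetric variables in $[-1,1]$ of variance at least $1/4$. By the Berry--Esseen theorem, it exceeds $2t$ with probability at least $\frac12-\frac{\eps}{2\sqrt{2\pi}}-O(d^{-1/2})\ge\frac12-\frac\eps4$. The claim follows from a Chernoff bound and from $n=(1+o(1))n_0$.
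\end{proof}

\subsection{From Independent Sets to Stable Suggestions}

We call a finite set $A$ of vectors \emph{separated} if $\norm{z+z'}>2t$ for all $z,z'\in A$, including $z=z'$. Its \emph{mass} is the probability that a freshly sampled node has its vector in $A$. The function $F$ in the next proof is the one from~\cite{OAI26}. The worst-case stability (b) is the additional property that we need.

\begin{lemma}\label{lem:stable}
Suppose that there is a separated set of mass at least $\eps/3$. Then there are vectors $Y(\bq,g)\in\R^{[d]\times\Lambda}$, defined for all tuples $\bq$ and all $g$, with the following properties.
\begin{enumerate}
\item[(a)] Each of the $d$ blocks satisfies $\norm{Y_j(\bq,g)}_1\le1$.
\item[(b)] If $\bq$ and $\bq'$ differ in one position, then $\norm{Y(\bq,g)-Y(\bq',g)}_2\le C$.
\item[(c)] Call position $j$ \emph{good for $\alpha$} if $\alpha$ covers $q_j$ and $|Y_{j,\alpha(q_j)}(\bq,g)|\ge\tau$. Let $Z(\bq,g)$ be the largest number of good positions for a consistent $\alpha$. If $\bq$ and $g$ are drawn as in Step~1, then $\E Z\ge\tau d$.
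\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the separated set and $F(z)=\frac12(\dist(z,-A)-\dist(z,A))$, with distances measured in our seminorm. Then $F$ is odd and $1$-Lipschitz, and $F>t$ on $A$. Define $f_\bq(g)=F(z(\bq,\psi(g)))$. This function is odd in $g$. By~\eqref{eq:norm} and monotonicity,
\begin{equation}\label{eq:lip}
|f_\bq(g+x)-f_\bq(g)|\le\norm{z(\bq,x)}\le\sqrt d\,\norm x_2 .
\end{equation}
If $\bq$ and $\bq'$ differ in one position, then $|f_\bq-f_{\bq'}|\le2$ everywhere. The rounding in Step~1 moves a vector by at most $1\le t/2$. Hence, $f_\bq(g)\ge t/2$ with probability at least $\eps/3$, and $\E f_\bq(g)^2\ge\eps t^2/12=2\nu d$.

Let $\rho=\sqrt{1-\nu}$, and let $g'$ be an independent standard Gaussian vector. We define
\[
Y(\bq,g)=\nabla_g\E_{g'}\big[f_\bq(\rho g+\sqrt\nu g')\big]=\frac{\rho}{\sqrt\nu}\,\E_{g'}\big[g'\,f_\bq(\rho g+\sqrt\nu g')\big].
\]
By the second expression, the inner product of $Y(\bq,g)-Y(\bq',g)$ with any Euclidean unit vector is at most $2/\sqrt\nu=C$. This proves (b). By the first expression and~\eqref{eq:lip},
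\begin{equation}\label{eq:dual}
\langle Y(\bq,g),x\rangle\le\norm{z(\bq,x)}\qquad\text{for all }x.
\end{equation}
Taking for $x$ the signs of $Y$ in block $j$, and zeros elsewhere, proves (a).

For fixed $\bq$, let $W_k$ be the squared $L^2$-norm of the degree-$k$ Hermite component of $f_\bq$. Then $W_0=0$ because $f_\bq$ is odd, and $\sum_kkW_k=\E\norm{\nabla f_\bq}_2^2\le d$ by~\eqref{eq:lip}. Thus
\[
\E_g\norm Y_2^2=\sum_{k\ge1}k\rho^{2k}W_k\ge\sum_{k\ge1}(1-k\nu)W_k\ge\E_gf_\bq^2-\nu d .
\]
Averaging over $\bq$ gives $\E\norm Y_2^2\ge\nu d$. Now let $x$ consist of the signs of the entries of $Y$ of absolute value at least $\tau$, and of zeros elsewhere. Then $\norm{z(\bq,x)}=Z$ by~\eqref{eq:norm}. By (a), the remaining entries contribute at most $\tau d$ to $\norm Y_2^2$, and all entries are at most $1$ in absolute value. So \eqref{eq:dual} gives $Z\ge\langle Y,x\rangle\ge\norm Y_2^2-\tau d$. This proves (c), as $\nu-\tau=\tau$.
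\end{proof}

\subsection{From Stable Suggestions to an Assignment}

Let $Y$ be as in Lemma~\ref{lem:stable}. For the moment, fix $g$, a slot $(r,i)$, and a set $J$ of $h$ positions. We measure the support for a value $a\in\Sigma$ by
\[
V_a(\bq)=\Big(\sum_{j\in J}\ \sum_{\lambda:\ \lambda_{r,i}=a}Y_{j,\lambda}(\bq,g)^2\Big)^{1/2}.
\]
By (a), we have $\sum_aV_a(\bq)^2\le h$. By (b), changing one query changes $V_a$ by at most $C$.

The \emph{single-slot experiment} draws the pool and the masks as in Step~1, except in row $r$. In this row, the masks of the positions in $J$ contain exactly the slot $(r,i)$, and the other masks contain nothing.

\begin{lemma}\label{lem:lists}
There are lists $L(v)\subseteq\Sigma$ of size at most $h/\beta$, one for each variable $v$, such that in the single-slot experiment,
\[
\Pr\big[V_a(\bq)\ge C+1\text{ for some }a\notin L(v_i(e_r))\big]\le h(8dp)^{1/(d-1)} .
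\]
\end{lemma}
\begin{proof}
We condition on $v_i(e_r)=v$ throughout. The tuple $\bq$ is then determined by the masks and by the constraints $e_{r'}$ with $r'\ne r$. Let $f_a$ be the probability over the masks that $V_a(\bq)\ge1$, viewed as a function of these constraints, and let $w_a=\E f_a$. Since $\sum_aw_a\le h$, the list $L(v)=\{a:w_a\ge\beta\}$ has size at most $h/\beta$.

Fix the pool. The $d$ masks are independent. If $V_a\ge C+1$, then $V_a\ge1$ still holds after any change of one mask. The Loomis--Whitney inequality therefore gives
\begin{equation}\label{eq:lw}
\Pr_{\text{masks}}[V_a(\bq)\ge C+1]\le f_a^{\,1+1/(d-1)} .
\end{equation}

Next, fix only the center $c$, so that the constraints $e_{r'}$ are independent. For a choice $I$ of all masks, let $\phi_I$ be the indicator of $V_a\ge1$, as a function of these constraints. Then $f_a=\E_I\phi_I$. For a nonempty set $U$ of rows other than $r$, the Efron--Stein component $\phi_I^{=U}$ vanishes unless every row in $U$ meets some mask. The latter has probability at most $4dp$. By Cauchy--Schwarz, $\norm{f_a^{=U}}_2^2\le4dp\,\E_I\norm{\phi_I^{=U}}_2^2$. Summing over $U$ shows that the variance of $f_a$ given $c$ is at most $4dp\,\bar f_a(c)$. We now average over $c$ and apply~\eqref{eq:hiding} to obtain
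\[
\E f_a^2\le\E\bar f_a(c)^2+4dp\,w_a\le w_a(w_a^\eta+4dp).
\]
For $a\notin L(v)$, this is at most $8dp\,w_a$ by the choice of $\beta$. By~\eqref{eq:lw} and H\"older's inequality, such an $a$ satisfies
\[
\Pr[V_a(\bq)\ge C+1]\le(\E f_a)^{1-1/(d-1)}(\E f_a^2)^{1/(d-1)}\le w_a(8dp)^{1/(d-1)} .
\]
The lemma follows by summing over $a$.
\end{proof}

We now apply this lemma to the four variables of one constraint at the same time.

\begin{lemma}\label{lem:sound}
If there is a separated set of mass at least $\eps/3$, then $\Psi$ has value at least $\sigma$.
\end{lemma}
\begin{proof}
Draw $g$, a pool, and masks as in Step~1, and let $\bq$ be the resulting tuple. Independently, draw $d$ fresh masks and four uniformly random disjoint sets $J_1,\dots,J_4$ of $h$ positions each. Let $K_i=\bigcup_{i'\ne i}J_{i'}$. Let $\bq^i$ be the tuple that arises from the same pool when the positions in $K_i$ use their fresh masks. Let $\mathcal E$ be the event that both of the following hold.
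\begin{itemize}
\item All positions in $J_1\cup\dots\cup J_4$ are good for one consistent $\alpha$, with respect to $(\bq,g)$.
\item For each $i$, the restriction of $Y(\bq,g)-Y(\bq^i,g)$ to the blocks in $J_i$ has Euclidean norm at most $1$.
\end{itemize}
By (c) and Jensen's inequality, the first condition holds with probability at least
\[
\E\big[(\max\{Z-4h,0\}/d)^{4h}\big]\ge(\tau-4h/d)^{4h}\ge\kappa .
\]
By (b), we have $\norm{Y(\bq,g)-Y(\bq^i,g)}_2\le3hC$. Given $g$, $\bq$, $\bq^i$, and $K_i$, the set $J_i$ is a uniformly random $h$-subset of the $d-3h$ positions outside $K_i$. By Markov's inequality, the second condition fails with probability at most $4(3hC)^2h/(d-3h)\le\kappa/4$. Hence, $\Pr[\mathcal E]\ge3\kappa/4$.

We next modify the experiment. Before forming the tuples, pick a uniformly random row $r$. Overwrite this row in the original masks so that, for each $i$, slot $(r,i)$ belongs to exactly the masks of the positions in $J_i$. In the unmodified experiment, the number $X$ of rows with this pattern is binomial with parameters $P$ and $p_0$. If we forget $r$, the modified experiment has density $X/(Pp_0)$ with respect to the unmodified one. Their total variation distance is thus at most $(Pp_0)^{-1/2}\le\kappa/4$. So $\mathcal E$ has probability at least $\kappa/2$ in the modified experiment, which we consider from now on.

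Let $V^i_a$ and $L_i$ denote the support and the lists of Lemma~\ref{lem:lists} for $g$, the slot $(r,i)$, and the set $J_i$. Suppose that $\mathcal E$ occurs with the assignment $\alpha$. Then $\alpha$ assigns all four variables of $e_r$, and so it satisfies $e_r$. For $a_i=\alpha(v_i(e_r))$, we have $V^i_{a_i}(\bq)\ge\tau\sqrt h\ge C+2$, and therefore $V^i_{a_i}(\bq^i)\ge C+1$.

Except with probability $4dp$, no fresh mask meets row $r$. If we delete row $r$ from the fresh masks, then given $(g,r,J_1,\dots,J_4)$, the pool and $\bq^i$ are distributed exactly as in the single-slot experiment. By Lemma~\ref{lem:lists} and~\eqref{eq:params}, with probability at least $\kappa/2-\kappa/4$, the constraint $e_r$ is therefore satisfied by values from the lists $L_i(v_i(e_r))$.

Fix $(g,r,J_1,\dots,J_4)$ such that this probability is at least $\kappa/4$. The lists are now fixed, and $e_r$ is still a random constraint of $\Psi$. Assign to each variable $v$ an independent uniformly random element of $L_1(v)\cup\dots\cup L_4(v)$, or any value if this set is empty. A random constraint is then satisfied with probability at least $\frac\kappa4(\frac\beta{4h})^4=\sigma$.
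\end{proof}

\section{Centered CSPs of Almost Linear Size}\label{sec:csp}

We prove Lemma~\ref{lem:csp} by constructing a CSP whose variables are located at the points of $X=\F_2^k$. Let $M=2^k$. We fix an absolute constant $c_0$, the dimension $m=c_0k$, and a linear map $\pi:\F_2^m\to X$ whose transpose generates a code of minimum distance at least $k$. Thus, $\pi^{\mathsf T}a$ has Hamming weight at least $k$ for all $a\neq0$.

For $\xi\in(0,1/4)$, a \emph{$\xi$-step} $(x,u)$ consists of a uniformly random $x\in X$ and an independent $u\in\F_2^m$ whose entries are independently $1$ with probability $\xi$. The step leads from $x$ to $y=x+\pi(u)$. The transition matrix $Q$ of this random walk is symmetric. Its eigenvectors are the characters of $X$, and its nontrivial eigenvalues lie in $[0,(1-2\xi)^k]$. For every $\ell\ge1/\xi$, we have $M(1-2\xi)^{k\ell}\le1/2$, and hence
\begin{equation}\label{eq:mix}
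\frac1{2M}\le Q^\ell(x,y)\le\frac2M\qquad\text{for all }x,y\in X .
\end{equation}
Similarly, a step has $y=x$ with probability $o(1)$. We write $H$ for the binary entropy function.

\subsection{Routing Along Random Walks}

Our starting point is a standard amplification by expander walks (cf.~\cite{FGL96,AFWZ95}).

\begin{lemma}\label{lem:base}
For every $\beta_0>0$, there is a polynomial-time reduction from 3-CNF formulas $\varphi$ with $N$ clauses to systems of binary constraints over a constant alphabet, in which each variable occurs in $O(1)$ constraints. The number of variables is $M=2^k$ with $N\le M\le N^{1+o(1)}$. If $\varphi$ is satisfiable, so is the system. Otherwise, every consistent partial assignment assigns fewer than $\beta_0M$ variables.
\end{lemma}
\begin{proof}
Take the quasi-linear PCP and put a constant-degree expander on its constraints. For walks of a sufficiently large constant length, any set that contains at most a $1-\eps_0$ fraction of the constraints contains less than a $\beta_0/2$ fraction of the walks entirely~\cite{AFWZ95}. Create a new variable for each walk, and a second one for some of the walks to reach a power of two. A value of a new variable specifies the values of the old variables in the constraints on its walk.

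Whenever two new variables, possibly equal, involve a common old variable, we add a constraint. It requires that their values agree on all common old variables and satisfy the old constraints on both walks. A consistent partial assignment then defines a single assignment to the old variables that satisfies all constraints on the walks in its domain.
\end{proof}

\begin{lemma}\label{lem:routing}
For all $\gamma,\xi\in(0,1/4)$, there is a randomized polynomial-time algorithm that maps a 3-CNF formula $\varphi$ with $N$ clauses to a number $k$ with $N\le2^k\le N^{1+o(1)}$, a length $B=\Theta(2^{H(2\xi)m})$, and circuits $C_{x,y}$ of size $O(B)$ for $x,y\in X$. Each circuit reads two labels in $\{0,1\}^B$. With probability $1-o(1)$, the following holds.
\begin{itemize}
\item If $\varphi$ is satisfiable, there are labels $(\lambda_x)_{x\in X}$ such that every $C_{x,y}$ accepts $(\lambda_x,\lambda_y)$.
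\item Otherwise, for all labels $(\lambda_x)_{x\in X}$, the circuit $C_{x,y}$ of a random $\xi$-step accepts $(\lambda_x,\lambda_y)$ with probability less than $\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\ell\ge1/\xi$ be an even constant and $\gamma'=(\gamma/2)^\ell$. Apply Lemma~\ref{lem:base} with $\beta_0=\gamma'/16$, and identify the variables with the points of $X$. Call $u\in\F_2^m$ \emph{light} if its weight is at most $2\xi m$. There are at most $L=\lceil2^{H(2\xi)m}\rceil$ light vectors, and the vector of a random step is light with probability $1-o(1)$.

For each constraint $(a,b)$, we create $K$ independent \emph{packets}, where $K$ is a sufficiently large constant multiple of $L$. A packet picks a uniformly random point $w\in X$. It then independently picks two random walks with $\ell$ steps, starting at $a$ and at $b$, and each conditioned on ending at $w$. Let $U_x$ consist of $x$ and of both variables of every packet that visits $x$.

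By~\eqref{eq:mix}, the probability of any particular walk of a packet is at most twice its probability under the unconditioned random walk. As $Q$ is doubly stochastic and only $O(K)$ walks start at each point, the expected number of packets that visit $x$ is $O(K)$. By a Chernoff bound, all sets $U_x$ have size $O(K)$ with probability $1-o(1)$. The label of $x$ encodes an assignment to $U_x$. The circuit $C_{x,y}$ checks that both assignments are consistent and that they agree on $U_x\cap U_y$. If $\varphi$ is satisfiable, the restrictions of a satisfying assignment are accepted everywhere.

Now let $\varphi$ be unsatisfiable. Fix an assignment $\alpha$ to all $M$ variables. Fix also a symmetric set $E'$ of pairs $(x,y)$ that has probability at least $\gamma/2$ under a random step, and in which each $x+y$ is the image of a light vector. Call a packet a \emph{witness} if $\alpha$ violates its constraint and all steps of both of its walks lie in $E'$. We show that with probability $1-o(1)$, there is a witness for every choice of $(\alpha,E')$.

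Let $Q'$ arise from $Q$ by setting the entries outside $E'$ to zero. Since $Q'$ is symmetric and $\ell$ is even, Jensen's inequality applied to its spectral decomposition gives
\[
\frac1M\sum_{a,w}Q'^{\,\ell}(a,w)\ge\Big(\frac1M\sum_{x,y}Q'(x,y)\Big)^\ell\ge\gamma' .
\]
(This is the easy case of the Blakley--Roy inequality.) The conditioned walk from $a$ to $w$ stays in $E'$ with probability $\phi(a,w)=Q'^{\,\ell}(a,w)/Q^\ell(a,w)$. By~\eqref{eq:mix}, the average of $\phi$ is at least $\gamma'/2$. So for at least a $\gamma'/8$ fraction of the points $w$, the set $W_w=\{a:\phi(a,w)\ge\gamma'/4\}$ has size at least $\gamma'M/8=2\beta_0M$. Inside such a set, $\alpha$ violates at least $\beta_0M$ constraints, because removing one variable of each violated constraint leaves a consistent partial assignment. The expected number of witnesses is thus at least
\[
K\cdot\frac{\gamma'}8\cdot\beta_0M\cdot\Big(\frac{\gamma'}4\Big)^2=\Omega(KM).
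\]
The packets are independent, so there is no witness with probability $e^{-\Omega(KM)}$. There are only $2^{O(LM)}$ choices of $(\alpha,E')$, and a union bound applies if $K/L$ is large enough.

Suppose finally that some labels are accepted with probability at least $\gamma$. Let $E'$ be the set of accepted pairs whose sum is the image of a light vector, and let $\alpha(a)$ be the value of $a$ in the label $\lambda_a$. Consider a witness for $(\alpha,E')$, with constraint $(a,b)$ and endpoint $w$. The values of $a$ and $b$ are preserved along both walks, so $\lambda_w$ assigns $\alpha(a)$ to $a$ and $\alpha(b)$ to $b$. This contradicts the consistency of $\lambda_w$.
\end{proof}

\subsection{Reducing the Alphabet}\label{sec:alphabet}

Given $\sigma$, we apply Lemma~\ref{lem:routing} with $\gamma=\sigma^3/256$. We now replace the $B$-bit labels by variables over a constant alphabet. The constants that we introduce here depend on $\sigma$, but not on $\xi$.

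\medskip
\noindent\textbf{Encoding the labels.}
Take a good binary linear code for messages of length $B$, and create one symbol for each $b$-tuple of its positions. For a large constant $b$, this gives a linear code $\Enc$ of length $n_1=B^{O(b)}$ over $\{0,1\}^b$, in which distinct codewords agree in at most a $\sigma^2/64$ fraction of the positions. Any word agrees with at most $8/\sigma$ codewords in a $\sigma/4$ fraction of the positions. Indeed, $\lceil8/\sigma\rceil$ such codewords would, by inclusion--exclusion, cover a fraction of at least $2-3/4>1$ of the positions.

\medskip
\noindent\textbf{A game for each step.}
For a step from $x$ to $y$, apply the assignment tester to the circuit that accepts exactly the pairs $(\Enc(\lambda),\Enc(\lambda'))$ for which $C_{x,y}$ accepts $(\lambda,\lambda')$. We obtain the following two-player game. The first player's question $\omega$ consists of a random constraint of the tester and an independent uniformly random index $i(\omega)\in[n_1]$. She answers with values for the $k_0$ variables of the constraint and for the $2b$ input bits that form the $i(\omega)$-th symbols of the two words. We call these two symbols her \emph{claim}. The second player's question $\omega'$ is a random one of these $k_0+2b$ variables, and he answers with its value. They win if her answer satisfies the constraint and agrees with his.

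For every accepted pair $(\lambda,\lambda')$, the players can always win while making claims according to the two codewords. Conversely, let $c_1=(k_0+2b)(1+2b/\rho_0)$. We will use the following fact.
\begin{quote}
$(*)$\quad If two independent randomized strategies lose with probability $l<1/c_1$, then there is an accepted pair $(\lambda,\lambda')$ such that the claim differs from $(\Enc(\lambda)_{i(\omega)},\Enc(\lambda')_{i(\omega)})$ with probability at most $c_1l$.
\end{quote}
To see this, fix the randomness of the second player without increasing the loss. His answers then form an assignment. Except with probability $(k_0+2b)l$, the first answer satisfies the constraint and agrees entirely with this assignment. So the input part of the assignment is within relative distance $(k_0+2b)l/\rho_0<1$ of an accepted input. It differs from this input in at most a $2b(k_0+2b)l/\rho_0$ fraction of the indices $i$, which proves $(*)$.

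\medskip
\noindent\textbf{The CSP \boldmath$\Psi$.}
Let $R\gg R_0$ be constants. There is a \emph{point variable} $[x,i]$ with values in $\{0,1\}^b$ for each $x\in X$ and $i\in[n_1]$. For each step $(x,u)$, each of the two players, and each $R$-tuple of questions to this player, there is a \emph{step variable} whose value is an $R$-tuple of answers. We regard all these sets of values as images of one alphabet $\Sigma$.

\begin{framed}
\noindent\textbf{Sampling a Constraint of \boldmath$\Psi$}
\begin{enumerate}
\item Draw a $\xi$-step $(x,u)$ and let $y=x+\pi(u)$.
\item Draw $j\in\{0,\dots,R_0-1\}$, a set $J\subseteq[R]$ of size $j$, and an index $r\in[R]\setminus J$, all uniformly.
\item For each coordinate in $J$, draw a pair of questions from the game of the step. For each other coordinate, draw the two questions independently from their marginal distributions. This gives tuples $\vec\omega$ and $\vec\omega'$. Let $i=i(\omega_r)$.
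\item The four variables are the step variables of $\vec\omega$ and of $\vec\omega'$ and the point variables $[x,i]$ and $[y,i]$. The constraint requires that the answers win in all coordinates in $J$, and that the claim in coordinate $r$ equals the values of the two point variables.
\end{enumerate}
\end{framed}

For each step, there are at most $B^{c_2}$ possible constraints, where $c_2$ depends only on $\sigma$. In particular, $\Psi$ has polynomial size.

\begin{lemma}\label{lem:alphabet}
Assume that the conclusion of Lemma~\ref{lem:routing} holds, and let $R_0$ and then $R$ be sufficiently large in terms of $\sigma$. Then $\Psi$ has value $1$ if $\varphi$ is satisfiable, and value less than $\sigma$ otherwise.
\end{lemma}
\begin{proof}
If $\varphi$ is satisfiable, we encode the accepted labels in the point variables and play the winning strategy in each coordinate. Suppose now that an assignment satisfies a $\sigma$ fraction of the constraints. For at least a $\sigma/2$ fraction of the steps, it satisfies at least a $\sigma/2$ fraction of the constraints of the step. Fix such a step from $x$ to $y$.

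Let $A$ and $A'$ be the answer tuples for $\vec\omega$ and $\vec\omega'$. Let $\mathcal Z=(J,r,\omega_J,\omega'_J,A_J,A'_J)$, and let $\mathcal W$ be the event that all coordinates in $J$ are won. This event is determined by $\mathcal Z$. Each $\mathcal Z$ defines randomized strategies for a single game. On question $\omega$, the first player samples $A_r$ conditioned on $(J,r,\omega_J,A_J)$ and on $\omega_r=\omega$, and she answers arbitrarily if this condition is impossible. The second player acts analogously. In the \emph{ideal experiment}, we draw $\mathcal Z$ and then let these strategies play on a fresh pair of questions from the game.

Let $a_0$ bound the number of answers in one game. Given $J$ and $\omega_J$, the other questions in $\vec\omega$ are independent. The sum of their mutual informations with $A_J$ is therefore at most $R_0\ln a_0$. By Pinsker's inequality, further conditioning on $r$ and $\omega_r$ changes the distribution of $A_J$ by at most
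\[
\eps_1=\sqrt{R_0\ln a_0/(R-R_0)}
\]
in expected total variation distance. The same holds for the second player. This has two consequences, for each fixed $j$.

First, the distribution of $(\mathcal Z,\omega_r,A_r)$ is within distance $\eps_1$ of its counterpart in the ideal experiment. Second, suppose that we draw the questions in coordinate $r$ from the game as well. Given $J$, $r$, and the questions in $J\cup\{r\}$, the two answer tuples are independent. So the joint distribution of $\mathcal Z$ and of the questions and answers in coordinate $r$ is then within distance $2\eps_1$ of the ideal experiment.

Let $p_j$ be the probability of $\mathcal W$ when $|J|=j$, for $0\le j\le R_0$. Let $l(\mathcal Z)$ be the probability that the strategies of $\mathcal Z$ lose. The second consequence gives
\[
p_{j+1}\le p_j-\E\big[\mathbf 1_{\mathcal W}\,l(\mathcal Z)\ \big|\ |J|=j\big]+2\eps_1 .
\]
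Averaging over $j$ yields $\E[\mathbf 1_{\mathcal W}\,l(\mathcal Z)]\le1/R_0+2\eps_1$. Let $m(\mathcal Z)$ be the probability that the claim of the first strategy on a fresh question $\omega$ equals the values of $[x,i(\omega)]$ and $[y,i(\omega)]$. The first consequence gives $\E[\mathbf 1_{\mathcal W}\,m(\mathcal Z)]\ge\sigma/2-\eps_1$. We choose $R_0$ and then $R$ such that $\eps_1+c_1(1/R_0+2\eps_1)\le\sigma/4$. Then some $\mathcal Z$ satisfies
\[
m(\mathcal Z)-c_1l(\mathcal Z)\ge\sigma/4 .
\]
By $(*)$, the circuit $C_{x,y}$ accepts a pair of labels whose encodings agree with the point variables of $x$ and of $y$, respectively, in at least a $\sigma/4$ fraction of the positions.

Each point has at most $8/\sigma$ labels with this much agreement. Choose one of them at random, independently for each point. A random step is then accepted with probability at least $(\sigma/2-o(1))(\sigma/8)^2\ge\gamma$, where the $o(1)$ accounts for steps with $y=x$. By Lemma~\ref{lem:routing}, $\varphi$ is satisfiable.
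\end{proof}

\subsection{Subcubes as Centers}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:csp}}]
Choose $\theta\in(0,1/8)$ such that $c_0(H(2\theta)+4\theta P)\le\delta/3$. Let $\lambda=4^{-P}$, and let $\eta$ be given by hypercontractivity for $\mu_0=\theta/4$ and $\lambda$. Thus, $\eta$ depends only on $P$ and $\delta$. Given $\sigma$, take $\Sigma$ and $c_2$ from Section~\ref{sec:alphabet}, and choose $\xi\le\theta/2$ such that $c_0c_2P\,H(2\xi)<\delta/3$. Property (i) is Lemma~\ref{lem:alphabet}.

A center $c=(o,S)$ consists of a uniformly random point $o\in X$ and a set $S\subseteq[m]$ that contains each coordinate independently with probability $\theta$. To sample from $\mu_c$, we draw vectors $w,u\in\F_2^m$ that vanish outside $S$. On $S$, the entries of $w$ are uniform and the entries of $u$ are $1$ with probability $\xi/\theta$, all independently. We set $x=o+\pi(w)$ and continue as in Section~\ref{sec:alphabet} with the step $(x,u)$. The point $x$ is uniform and independent of $(S,u)$. Averaged over $c$, the pair $(x,u)$ is therefore a $\xi$-step, as required.

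We next prove (iii). With probability $1-o(1)$, we have $|S|\le2\theta m$. The number of pools that arise from such centers is at most
\[
M\cdot2^{H(2\theta)m}\cdot2^{4\theta mP}\cdot B^{c_2P}\le M^{1+2\delta/3}\le N^{1+\delta}.
\]
The \emph{location} of a point variable is its point, and the location of a step variable is the starting point of its step. Each of the four variables of a random constraint has a uniformly distributed location. So a given variable occurs with probability at most $4/M\le4/N$.

To prove (ii), condition on $v_i(e)=v$, and let $x_v$ be the location of $v$. The distribution $\mu_c$ depends only on $S$ and on the coset $o+\pi(\F_2^S)$, which contains $x_v$. Hence, $\bar f(c)$ is now a function of $S$ alone.

If $v$ is a point variable, then $S$ keeps its original distribution, because the location and the index of $v$ are uniform and independent of $S$. If $v$ is a step variable of a step $(x,u)$, then $S$ contains the support of $u$, and it contains each other coordinate independently with probability $(\theta-\xi)/(1-\xi)$. In both cases, $S$ consists of a fixed set and of \emph{free} coordinates that are included independently with a common probability $\theta_1\in[\theta/2,\theta]$.

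Given $S$, we can generate a pool from steps $(x_v+\pi(w_r),u_r)$ for $r\in[P]$. Once these steps are known, the rest of the pool is independent of $S$. For each coordinate, consider the column formed by the $2P$ entries of $w_1,u_1,\dots,w_P,u_P$. The columns are independent. A column outside $S$ is zero, and a column in $S$ is zero with probability at least $4^{-P}=\lambda$. We may therefore generate the pool in two stages. First, we delete each free coordinate of $S$ independently with probability $\lambda$ and set its column to zero. Let $S'$ be the set of the remaining free coordinates of $S$. Second, we draw the columns in $S'$ from the appropriate residual distribution, and then we draw everything else. The second stage depends on $S$ only through $S'$. So there is a $[0,1]$-valued function $g$ with $\bar f(c)=\E[g(S')\mid S]$.

Let $S'$ and $S''$ be two independent outcomes of the first stage for the same $S$. Their indicators in a free coordinate both have mean $\theta_1(1-\lambda)\in[\theta/4,1/2]$, and their correlation is
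\[
\frac{(1-\lambda)(1-\theta_1)}{1-\theta_1(1-\lambda)}\in[0,1-\lambda].
\]
Hypercontractivity gives $\E\bar f(c)^2=\E[g(S')g(S'')]\le\E[g(S')]^{1+\eta}=\E[\bar f(c)]^{1+\eta}$, which is~\eqref{eq:hiding}.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:reduction}}]
We output the graph of Section~\ref{sec:graph}. By Lemma~\ref{lem:basic}, only the unsatisfiable case remains. By Lemma~\ref{lem:csp}(iii), and because there are only constantly many masks and rounded weights, some set $\mathcal V$ of $O(N^{1+\delta/3})$ vectors has mass $1-o(1)$. By Cauchy--Schwarz, the expected $\ell_1$-distance on $\mathcal V$ between the masses and the empirical frequencies among the $n_0$ sampled nodes is at most $\sqrt{|\mathcal V|/n_0}=o(1)$. With probability $1-o(1)$, the mass and the empirical frequency of every set of vectors thus differ by $o(1)$.

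Suppose that $G$ has an independent set of size larger than $\eps n$. It contains at most $\eps n_0/4+1$ short nodes and $o(n_0)$ inner tree nodes, and so it contains at least $\eps n_0/2$ long nodes. Their vectors form a separated set of mass at least $\eps/3$. By Lemma~\ref{lem:sound}, $\Psi$ has value at least $\sigma$. This contradicts Lemma~\ref{lem:csp}(i).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:congest}}]
Let $T=O(n^a)$ be the round complexity and $p_1>0$ the success probability of the algorithm. Apply Theorem~\ref{thm:reduction} with the parameters $\eps/8$ and an arbitrarily small $\delta'\le\delta$. Reject if the maximum degree of $G$ exceeds $n^{\delta'}$. Otherwise, run the algorithm on $G$ for $T$ rounds with the identifiers $1,\dots,n$, and accept if it outputs a vertex cover with fewer than $(1-\eps/8)n$ nodes. Since $(2-\eps)(1/2+\eps/8)<1-\eps/8$, a satisfiable formula is accepted with probability at least $p_1-o(1)$. An unsatisfiable formula is accepted with probability $o(1)$.

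There are $2^{O(N\log N)}$ formulas with $N$ clauses. Repeat the test $O(N\log N)$ times, and accept if at least a $p_1/2$ fraction of the runs accept. By a Chernoff bound and a union bound, one fixed choice of all randomness gives the correct answer for all formulas.

With the randomness fixed, the messages and the output of a node are functions of its identifier, the identifiers of its neighbors, and the messages it has received. These take $O(Tn^{\delta'}\log n)$ bits, so each of the functions has a circuit of size $2^{O(Tn^{\delta'}\log n)}$. The reduction, the delivery of messages, and the final check have circuits of polynomial size. Hence, 3SAT has circuits of size
\[
2^{O(N^{(1+\delta')(a+\delta')}\log N)} .
\]
Letting $\delta'$ tend to $0$ gives $s^*\le a$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sequential}}]
We may assume that $\eps\le1$. Use the test from the previous proof with the sequential algorithm, and choose $\delta'$ such that $a(1+\delta')\le a'$. The test runs in time $\poly(N)+2^{O(n^a)}=2^{O(N^{a'})}$, and a constant number of repetitions gives bounded error.
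\end{proof}

\end{document}
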